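\documentclass[10pt,reqno,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathfrak s}
\newcommand{\q}{\mathfrak q}
\newcommand{\g}{\mathbf g}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathbf F}
\newcommand{\bu}{\mathbf u}
\newcommand{\bd}{\mathbf d}
\newcommand{\bff}{\mathbf f}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\varkappa}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
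\newcommand{\one}{\mathbf 1}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\title{Nonlinear stability of de Sitter space\\ in the vanishing $\Lambda$ limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that de Sitter space is nonlinearly stable under the Einstein vacuum equations, uniformly in the cosmological constant $\Lambda\in[0,3]$. The data are asymptotically flat perturbations of a flat slice. They have no symmetry, and their admissible size does not depend on $\Lambda$. The developments are future complete, and our estimates hold up to the conformal boundary. As $\Lambda\to0$ the developments converge to a perturbation of Minkowski space, and the wave crossing the cosmological horizon converges to its radiation field at null infinity. The estimates and the convergence also hold in the external region of black hole data of any mass and angular momentum. This proves the Minkowski analogue of the vanishing $\Lambda$ stability conjecture of Fang, Szeftel and Touati, and a version of that conjecture in the external region. The full conjecture for black holes remains open.
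\end{abstract}

\tableofcontents

\section{Introduction}

A Lorentzian metric $\g$ in dimension $3+1$ describes a vacuum with cosmological constant $\Lambda$ if
\begin{equation}\label{EVE}
\Ric(\g)=\Lambda\g .
\end{equation}
We write $\Lambda=3H^2$ with $H\ge0$. The stability theory of \eqref{EVE} has grown in two separate branches, $\Lambda=0$ and $\Lambda>0$. An isolated system in our universe falls between them: $\Lambda$ is positive, but it is minute on the scale of the system. This article gives one nonlinear theorem that covers both branches and the passage from one to the other.

\subsection{The de Sitter and Minkowski spacetimes}

Let $m=-dt^2+dx^2$. The expanding half of de Sitter space is
\[
\g_H=\Theta^{-2}m,\qquad \Theta=1-Ht,\qquad t<1/H,\quad x\in\R^3 .
\]
Its conformal boundary is $\{t=1/H\}$, and the cosmological horizon of the observer at $x=0$ is $\{r=1/H-t\}$. At $H=0$ we have Minkowski space. The limit $H\to0$ is singular. A wave emitted near the origin travels as in Minkowski space for a long time. It meets the horizon at $t=r=1/(2H)$, where $\g_H-m$ is of order one, and it ends on a spacelike boundary instead of a null one.

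\subsection{Stability}

\subsubsection{Stability for fixed $\Lambda$}

Minkowski space is stable by the theorem of Christodoulou and Klainerman \cite{CK}. Klainerman and Nicol\`o \cite{KN} treated the exterior of a light cone, and Lindblad and Rodnianski \cite{LR} gave a proof in wave coordinates. See \cite{HV20,LOW,Sh} for finer asymptotics and weaker decay assumptions. Kerr stability was proved for slow rotation in \cite{KS} and its companion papers, and recently in the full subextremal range \cite{Hi26,Sz}.

For $\Lambda>0$, de Sitter space is stable by Friedrich's theorem \cite{Fr}; see also \cite{Ri,Le}. Slowly rotating Kerr--de Sitter black holes are stable by \cite{HV18}, and their expanding region is treated in \cite{FS,HV24}. These results use exponential decay at a rate comparable to $H$, and they give nothing uniform as $H\to0$. Indeed, rescale a perturbation of amplitude $\e$ and unit width so that $\Lambda=3$. Its $\dot H^k$ norm becomes $\e H^{3/2-k}$. The theorems for de Sitter space therefore apply only if $\e$ is below a positive power of $\Lambda$.

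\subsubsection{The vanishing $\Lambda$ conjecture}

Fang, Szeftel and Touati \cite{FST} conjecture the following. If perturbed Kerr--de Sitter data converge as $\Lambda\to0$ to a small perturbation of Kerr data, then the developments converge on the whole range $t,r\ls\Lambda^{-1/2}$. They expect polynomial decay on that range and exponential decay afterwards. They prove the corresponding linear estimates for the Teukolsky equation on slowly rotating backgrounds, and they single out the far region $r\sim\Lambda^{-1/2}$ as the one obstacle that is not perturbative.

Two nonlinear works are related. Costa \cite{Co} compares $\Lambda>0$ with $\Lambda=0$ for spherically symmetric scalar fields. Hintz's gluing of small black holes \cite{Hi24} gives, after rescaling, special families with $\Lambda\to0$ whose limit is exactly Kerr. We know of no earlier result for \eqref{EVE} that is uniform in $\Lambda$ and allows general radiating data.

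\subsection{Rough statement of the results}

\begin{theorem}[Rough statement of Theorem \ref{main}]
There is $\e_0>0$ with the following property for every $\Lambda\in[0,3]$. Vacuum data that are $\e_0$-close to the flat slice of de Sitter space, in the weighted norm of \cite{LR}, have a future complete development. It obeys Minkowskian decay estimates, with constants independent of $\Lambda$, up to the conformal boundary. The interior decay is polynomial for proper times $\ls\Lambda^{-1/2}$ and exponential afterwards.
\end{theorem}

\begin{corollary}[Rough statement of Corollary \ref{limit}]
If the data converge as $\Lambda\to0$, then the perturbations converge in weighted norms over the entire spacetime. The wave observed at $t\sim r\sim\Lambda^{-1/2}$, multiplied by the area radius, converges to the radiation field of the $\Lambda=0$ solution.
\end{corollary}

\begin{corollary}[Rough statement of Corollary \ref{bh}]
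The uniform estimates and the convergence hold outside an outgoing cone for asymptotically flat data of any size, in particular for black holes of any mass and angular momentum.
\end{corollary}

The case $\Lambda=0$ of the theorem is that of \cite{LR}; what is new is the uniformity in $\Lambda$ and the limit. We do not control the neighbourhood of a black hole at late times, and so we do not prove the conjecture of \cite{FST} in full.

\subsection{Sketch of the proof}

\subsubsection{The gauge}

We write $\g=\Theta^{-2}(m+h)$ and use a generalized wave gauge of the kind introduced by Ringstr\"om \cite{Ri}. Its linearization is the gauge of \cite{dVRS,ABK}. All first order terms containing $H$ then reduce exactly to the damping $2H\Theta^{-1}\p_th$. As in \cite{LR}, we subtract a mass term and use the gauge condition to improve the component $h_{LL}$.

\subsubsection{The uniform estimates}

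\paragraph{The conformal boundary.} The coefficient $H/\Theta$ blows up at $t=1/H$. The wave arrives there as a shell of relative thickness $H$, so it is not a small perturbation in the sense of \cite{Fr,Ri}. Lorentz boosts are transversal to the boundary, and each commutation with them would cost a power of $\Theta$. We commute instead with the boosts of de Sitter space, and we give the scaling field the weight $\Theta$. These fields still control $(1+|r-t|)\nabla$ with no loss. Derivatives tangent to the light cone gain the factor
\[
\ka=\frac1{(1+t)\Theta}\approx\frac1{1+t}+\frac H\Theta .
\]
The proof is arranged so that $\ka$ plays the role that $1/t$ has in Minkowski space.

\paragraph{The wave zone.} The null condition fails through one term, which is quadratic in the radiative part $\psi$ of $h$ and does not appear in the equation for $\psi$. We let the energy of $h$ grow slowly and prove a better bound for $\psi$. Giving different weights to different components is an idea from \cite{HV20,Hi23}. Tangential derivatives at top order are controlled by the ghost weight of Alinhac \cite{Al}, in the form used in \cite{LR}.

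\subsubsection{The vanishing $\Lambda$ limit}

Local convergence follows from compactness and uniqueness, as it does in \cite{FST}. A transport equation along outgoing rays then carries the convergence of the radiation out to $r\sim\Lambda^{-1/2}$.

\subsection{Organization of the article}

Section \ref{sec:dS} sets up the geometry and the vector fields. Section \ref{sec:red} derives the reduced equations. Section \ref{sec:main} defines the norms and states the results. Sections \ref{sec:boot} to \ref{sec:proof} prove the main theorem, and Section \ref{sec:lim} proves the corollaries. Appendix \ref{app} estimates the Cauchy data.

\section{The de Sitter spacetime}\label{sec:dS}

\subsection{Conventions}

Fix an integer $N\ge4$, and $0<\gamma\le1/4$ and $0<\delta\le\gamma/20$. Implicit constants may depend on these numbers but never on $H\in[0,1]$. If $H=0$, then $1/H=\infty$. Tensors are handled through their Cartesian components, $e$ is the Euclidean metric, $\p=(\p_t,\nabla)$ and $\Box=-\p_t^2+\Delta$. For $0\le t<1/H$ set $r=|x|$, $\omega=x/r$, $q=r-t$ and
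\begin{gather*}
\tau=1+t,\qquad \la=H/\Theta,\qquad \ka=(\tau\Theta)^{-1},\qquad \varrho=\langle Hx\rangle,\\
\s=(1+t^2+r^2)^{1/2},\qquad \q=\big\langle (r^2-t^2)/\s\big\rangle .
\end{gather*}
Then $H\tau\le2$ and
\begin{equation}\label{basic}
\la+\tau^{-1}=(1+H)\ka,\qquad \q\approx1+|q|,\qquad \s/\varrho\approx\min(\s,1/H)\gtrsim\tau .
\end{equation}
Let $L=\p_t+\p_r$, $\ell=dr-dt$ and $\pb_\alpha=\p_\alpha-\ell_\alpha\p_r$. Thus $\pb_0=L$ and the $\pb_i$ are angular derivatives.

\subsection{Spacetime regions}

The wave zone is $\W=\{\tau/2\le r\le4\tau\}$, and $\W'=\{\tau/4\le r\le8\tau\}$. Outside $\W$ we have $\q\approx\s$.

We work on a domain $\D$, with time slices $\Sigma_t$. It is either $\M=[0,1/H)\times\R^3$ or, for a small mass parameter $M$, the external region
\[
\M_e=\M\cap\{r\ge\underline r(t)\},\qquad \underline r(t)=\tau+\int_0^t\Big(b-\frac{2M\Theta}\tau\Big)dt',\qquad b=c_0\min(\ka,1)\,\tau^{-\gamma/2}.
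\]
The integral of $\min(\ka,1)\tau^{-\gamma/2}$ over $[0,1/H)$ is bounded uniformly in $H$, as one sees by splitting it at $t=1/(2H)$. We fix $c_0=c_0(\gamma)>0$ so small that $\int b\le1/4$. Then $\underline r$ is increasing and $\tau/2\le\underline r\le2\tau$. Up to a bounded shift, $r=\underline r(t)$ is an outgoing light cone with its logarithmic mass correction.

\subsection{Commutator vector fields}

Let $S=t\p_t+x\cdot\nabla$, $\Omega_{ij}=x^i\p_j-x^j\p_i$ and
\[
K_i=x^i\p_t+t\p_i-Hx^iS+\tfrac H2(r^2-t^2)\p_i .
\]
The field $K_i$ is a Lorentz boost plus a special conformal field. It satisfies $\mathcal L_{K_i}m=-2Hx^im$ and $K_i\Theta=-Hx^i\Theta$, so it is a Killing field of $\g_H$. The letter $Z$ denotes any of $\p_t,S,\p_i,\Omega_{ij},K_i$, and we assign
\[
\rho_{\p_t}=\rho_S=\Theta,\qquad \rho_{\p_i}=\rho_{\Omega_{ij}}=1,\qquad \rho_{K_i}=\varrho^{-1}.
\]
For a word $Z^I$, let $\rho_I$ be the product of the $\rho_Z$ over its letters, and set
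\[
|\phi|_k=\sum_{|I|\le k}\rho_I|Z^I\phi| .
\]
A function $f$ is a \emph{symbol} if $|f|_k\ls1$ for all $k$, and a \emph{weight} if $f>0$ and $|f|_k\ls f$ for all $k$. Let $\V$ be the space of combinations of the fields $\rho_ZZ$ with symbol coefficients. We also use these notions on subregions.

\begin{lemma}\label{vf}
\begin{enumerate}
\item The functions $\Theta,\varrho,\s,\q$ are weights, $|x|_k\ls\s$ and $|t|_k\ls\s/\varrho$. Where $r\approx\tau$, the functions $r,\tau,\ka$ are weights and $\omega$ is a symbol.
\item The fields $\q\p_i$ and $\Theta\varrho^{-1}\q\p_t$ belong to $\V$. In $\W'$, so do the fields $\ka^{-1}\pb_\alpha$.
\item For $V\in\V$ we have $\rho_I|[Z^I,V]\phi|\ls|\phi|_{|I|}$. Also $\rho_I|[Z^I,\p]\phi|\ls|\p\phi|_{|I|-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $I$ contains $n$ fields $K_i$, then $Z^Ix^\mu$ is a polynomial of degree at most $n+1$. Its coefficients of degree $d\ge1$ are $O(H^{d-1})$. Since $H\s\ls\varrho$, this gives $|x^\mu|_k\ls\s$, so $\s$ and $\varrho$ are weights. The claims for $t$ and $\Theta$ follow together, by induction on $k$, from
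\[
\p_tt=1,\quad St=t,\quad K_it=\Theta x^i,\qquad \rho_Z\,Z\Theta/\Theta\in\{-H,\,-Ht,\,0,\,-Hx^i/\varrho\}.
\]
The fields $S$, $\Omega_{ij}$, $K_i$ multiply $r^2-t^2$ by $2$, $0$, $-Hx^i$. Hence $|r^2-t^2|_k\ls\s\q$, and $\q$ is a weight. The last assertion follows.

(2) Direct computation gives
\begin{align*}
(1-\tfrac{Ht}2)(r^2-t^2)\p_i&=x^i\Theta S-tK_i+x^j\Omega_{ji},\\
(r^2-t^2)\p_t&=x^iK_i+(Hr^2-t)S-\tfrac H2(r^2-t^2)\,x\cdot\nabla,\\
\ka^{-1}L&=\Theta S+\Theta\p_t+\Theta(1-q)\p_r,\qquad \pb_i=r^{-1}\omega^j\Omega_{ji}.
\end{align*}
Put $p=(r^2-t^2)/\s$. By (1), the first two identities give $p\p_i\in\V$ and $\Theta\varrho^{-1}p\p_t\in\V$. Now use $\q=\q^{-1}+(p/\q)p$. The last line gives the claim for $\pb$.

(3) The brackets with $\Omega_{ij}$ are the usual ones, $[\p_\alpha,S]=\p_\alpha$, $[K_i,K_j]=\Omega_{ij}$ and
\begin{gather*}
[\p_j,K_i]=e_{ij}(\Theta\p_t-Hx\cdot\nabla)-H\Omega_{ij},\qquad [\p_t,K_i]=\Theta\p_i-Hx^i\p_t,\\
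[S,K_i]=-Hx^iS+\tfrac H2(r^2-t^2)\p_i .
\end{gather*}
So $\rho_Z\rho_{Z'}[Z,Z']\in\V$, and $\rho_Z[Z,\p_\alpha]$ is a combination of the $\p_\beta$ with symbol coefficients. Iterate.
\end{proof}

By (2) and \eqref{basic}, outside $\W$ each $\p_\alpha$ is an element of $\V$ times a weight of size $O(\ka)$.

\subsection{Sobolev and Hardy inequalities}

Divide $\Sigma_t$ into spherical shells $A$ of thickness $\approx\q$, on each of which $\s$ and $\q$ vary by a bounded factor. We require that $\Sigma_t\cap\W$ be a union of shells. A division that is dyadic in $q$ inside $\W$ and dyadic in $r$ for $r\ge4\tau$ will do; if $\D=\M$, the innermost piece is the ball $r\le\tau/2$. Define a function that is constant on each shell by
\[
[\phi]=\Big(\frac1{|A|}\int_A|\phi|_N^2\,dx\Big)^{1/2}\quad\text{on }A,\qquad |A|\approx\s^2\q .
\]
The fields $\q\p_i$ and $\Omega_{ij}$ lie in $\V$ and are of unit size relative to $A$. The embedding $H^2\subset L^\infty$ on the rescaled shell therefore gives, since $N\ge4$,
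\begin{equation}\label{sob}
\sup_A|\phi|_{N-2}\ls[\phi],\qquad [\phi\phi']\ls[\phi][\phi'] .
\end{equation}
If $f>0$ varies by a bounded factor on each shell, then
\begin{equation}\label{ks}
\int_{\Sigma_t}f[\phi]^2\approx\int_{\Sigma_t}f|\phi|_N^2,\qquad [\phi]^2\ls\frac1{\s^2\q f}\int_{\Sigma_t}f|\phi|_N^2 .
\end{equation}
This is a form of the Klainerman--Sobolev inequality. It lets us treat $[\phi]$ as a pointwise quantity, although it involves top order derivatives.

Define $w(q)=1+\int_{-\infty}^qw'$, where
\[
w'=(1+|q|)^{-5/4}\ \ (q<0),\qquad w'=(1+q)^{2\gamma}\ \ (0\le q\le16/H),\qquad w'=0\ \ (q>16/H).
\]
Thus $w\approx1$ for $q\le0$ and $w\approx\min(\q,1/H)^{1+2\gamma}$ for $q\ge0$. In $\W'$ we have $q\le16/H$.

\begin{lemma}\label{hardy}
If $\phi$ tends to zero at infinity on $\Sigma_t$, then $\int_{\Sigma_t}w\q^{-2}|\phi|_N^2\ls\int_{\Sigma_t}w|\p\phi|_N^2$.
\end{lemma}

\begin{proof}
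Consider separately the ranges $R\le t$, $\ 0\le R-t\le1/H$ and $R-t\ge1/H$. In each,
\[
\int_0^R\frac{wr^2}{\q^2}\,dr\ls\frac{R^2w}{\q},\qquad \int_R^\infty\frac{dr}{wr^2}\ls\frac{\q}{R^2w},
\]
with the right sides evaluated at $r=R$. The product of the two integrals is bounded. By Muckenhoupt's criterion \cite{Mu}, this gives the radial inequality $\int w\q^{-2}\phi^2\ls\int w|\p_r\phi|^2$. For $r\ge2\tau$ we have $|\phi|_N\ls|\phi|+\q|\p\phi|_{N-1}$, which proves the lemma in that region. For $r\le2\tau$, apply the radial inequality to $Z^I\phi$ cut off to $r\le4\tau$, where $\varrho\approx1$. The cutoff error lies in the region already treated.
\end{proof}

\section{The reduced Einstein equations}\label{sec:red}

\subsection{The gauge}

Write $\g=\Theta^{-2}g$, $g=m+h$ and $G^{\alpha\beta}=g^{\alpha\beta}-m^{\alpha\beta}$. Let
\begin{gather*}
\Gamma_{\mu\alpha\beta}=\tfrac12(\p_\alpha g_{\beta\mu}+\p_\beta g_{\alpha\mu}-\p_\mu g_{\alpha\beta}),\qquad \Gamma_\mu=g^{\alpha\beta}\Gamma_{\mu\alpha\beta},\\
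Q_{\mu\nu}=g^{\alpha\beta}g^{\kappa\iota}\big(\p_\kappa g_{\alpha\mu}\p_\iota g_{\beta\nu}-\Gamma_{\mu\alpha\kappa}\Gamma_{\nu\beta\iota}\big).
\end{gather*}
Our gauge condition is
\begin{equation}\label{gauge}
\Gamma_\nu=2\la h_{0\nu}.
\end{equation}
Define the operator
\[
(Ph)_{\mu\nu}=g^{\alpha\beta}\p_\alpha\p_\beta h_{\mu\nu}-2\la\p_th_{\mu\nu}-\la^2\big(4\delta^0_{(\mu}h_{\nu)0}+2h_{00}m_{\mu\nu}\big).
\]

\begin{proposition}\label{reduced}
Under \eqref{gauge}, equation \eqref{EVE} is equivalent to
\begin{equation}\label{red}
Ph=2Q-2\la^2\big(G^{0\alpha}h_{0\alpha}\,g-h_{00}\,h\big).
\end{equation}
If a solution of \eqref{red} satisfies \eqref{gauge} and the constraint equations at $t=0$, then it satisfies \eqref{gauge} in the domain of dependence.
\end{proposition}

\begin{proof}
In this proof $\nabla$ is the connection of $g$. The conformal transformation law gives
\[
\Ric(\g)_{\mu\nu}-\Lambda\g_{\mu\nu}=\Ric(g)_{\mu\nu}+2\la\Gamma^0_{\mu\nu}+\big(\la\Gamma^0-3\la^2(g^{00}+1)\big)g_{\mu\nu}.
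\]
We also have the standard identity $\Ric(g)_{\mu\nu}=-\frac12g^{\alpha\beta}\p_\alpha\p_\beta g_{\mu\nu}+\nabla_{(\mu}\Gamma_{\nu)}+Q_{\mu\nu}$; see \cite{LSKOR}. Insert $\Gamma_\nu=2\la h_{0\nu}+\Upsilon_\nu$. Since $g_{0\alpha}=h_{0\alpha}-\delta^0_\alpha$ and $\p_t\la=\la^2$,
\[
\nabla_{(\mu}(2\la h_{\nu)0})+2\la\Gamma^0_{\mu\nu}=2\la\p_{(\mu}h_{\nu)0}+2\la^2\delta^0_{(\mu}h_{\nu)0}-2\la\Gamma_{0\mu\nu}=\la\p_th_{\mu\nu}+2\la^2\delta^0_{(\mu}h_{\nu)0}.
\]
Moreover $g^{0\alpha}h_{0\alpha}=g^{00}+1=G^{0\alpha}h_{0\alpha}-h_{00}$. So \eqref{red} says exactly that
\[
\Ric(\g)_{\mu\nu}-\Lambda\g_{\mu\nu}=\nabla_{(\mu}\Upsilon_{\nu)}+\la\Upsilon^0g_{\mu\nu}.
\]
The usual argument now applies. The constraints give $\p_t\Upsilon=0$ at $t=0$, and the Bianchi identity gives a homogeneous linear wave system for $\Upsilon$.
\end{proof}

The operator $P$ is diagonal. It acts as
\[
P_\sigma=g^{\alpha\beta}\p_\alpha\p_\beta-2\la\p_t-\sigma\la^2
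\]
with $\sigma=2$ on the components $h_{0\nu}$, and with $\sigma=0$ on the components $h_{ij}-h_{00}e_{ij}$. We call $\sigma$ the \emph{type} of the component. A computation gives
\begin{equation}\label{conj}
P_2(\Theta f)=\Theta\big(g^{\alpha\beta}\p_\alpha\p_\beta f-2\la G^{0\beta}\p_\beta f\big).
\end{equation}

\subsection{The mass term}

Fix a smooth $\chi$ with $\chi=0$ on $[0,1/8]$ and $\chi=1$ on $[1/4,\infty)$. Set
\[
h^0=\frac{2M\Theta\,\chi(r/\tau)}r\,(dt^2+dx^2),\qquad h=h^0+h^1 .
\]
Where $\chi=1$, this is the linearization of Schwarzschild--de Sitter in McVittie's coordinates, and it satisfies the linearization of \eqref{gauge}. By \eqref{conj} with $g=m$, equation \eqref{red} becomes $Ph^1=F$ with
\begin{equation}\label{F}
F=2Q-2\la^2\big(G^{0\alpha}h_{0\alpha}g-h_{00}h\big)-G^{\alpha\beta}\p_\alpha\p_\beta h^0-\Theta\,\Box\Big(\frac{2M\chi}r\Big)(dt^2+dx^2).
\end{equation}

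\subsection{The weak null structure}

For a symmetric tensor $a$, let $\Pi a$ be the trace-free part of its restriction to the spheres of constant $t$ and $r$, viewed as a Cartesian tensor. Set
\[
Y_\nu(a)=L^\alpha a_{\alpha\nu}-\tfrac12\ell_\nu\tr_ma .
\]
Let $Q_0$ be the quadratic form in $\p h$ obtained from $Q$ by replacing $g^{-1}$ with $m^{-1}$. The next lemma is the structure found in \cite{LR}.

\begin{lemma}\label{null}
If $\p_\alpha h$ is replaced by $\ell_\alpha a$, then $Q_0$ equals $-\frac14|\Pi a|^2\ell\otimes\ell$ plus a bilinear form in $(Y(a),a)$ whose coefficients are smooth in $\omega$.
\end{lemma}

\begin{proof}
In a null frame the components of $Y(a)$ are $a_{LL}$, $a_{LA}$ and the angular trace of $a$. So $Y$ is onto, and it suffices to treat the case $Y(a)=0$. The first term of $Q_0$ vanishes because $\ell$ is null. Using $L^\alpha a_{\alpha\nu}=\frac12\ell_\nu\tr a$, the second equals $-\frac14\ell_\mu\ell_\nu\big(a^{\alpha\beta}a_{\alpha\beta}-\frac12(\tr a)^2\big)$. Finally $a^{\alpha\beta}a_{\alpha\beta}=\frac12a_{L\underline L}^2+|\Pi a|^2$ and $\tr a=-a_{L\underline L}$, where $\underline L=\p_t-\p_r$.
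\end{proof}

Let $\zeta=\zeta(r/\tau)$ be a smooth cutoff, equal to $1$ on $\W$ and supported in $\W'$. The \emph{radiative part} of $h$ is
\[
\psi=\zeta\,\Pi h^1 .
\]
Since $\Pi e=0$, it is a combination of components of type $0$, and we give it type $0$.

\subsection{Commutation}

For a scalar $\phi$ of type $\sigma$, write
\[
D\phi=(\p\phi,\sigma\la\phi),\qquad \bar D\phi=\Theta^{\sigma/2}\pb(\Theta^{-\sigma/2}\phi)=\pb\phi+O(\la|\phi|).
\]

\begin{lemma}\label{comm}
Let $P^\circ=\Box-2\la\p_t-\sigma\la^2$. There are operators $\widetilde Z=Z+c_Z$, with $\rho_Zc_Z$ a symbol, such that
\[
\rho_I\big|P^\circ Z^I\phi-\widetilde Z^IP^\circ\phi\big|\ls\la|D\phi|_{|I|-1}.
\]
\end{lemma}

\begin{proof}
The fields $\p_i$ and $\Omega_{ij}$ commute with $P^\circ$. The operator $\Theta^2P^\circ=\Box_{\g_H}-\sigma H^2$ commutes with the Killing field $K_i$, so $P^\circ K_i=(K_i-2Hx^i)P^\circ$. With $R=2\Theta^{-1}\la(\p_t+\sigma\la)$ we have
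\[
P^\circ\p_t=\p_tP^\circ+HR,\qquad P^\circ S=(S+2)P^\circ+R .
\]
The factor $\Theta^{-1}$ is cancelled by $\rho_{\p_t}=\rho_S=\Theta$. Iterate, using Lemma \ref{vf}.
\end{proof}

\section{Main theorems}\label{sec:main}

\subsection{Norms}

Set $\theta=(\Theta/\tau)^{2\delta}$ and $W=\theta w$. For $T<1/H$ define
\begin{gather*}
\E[\phi](t)^2=\int_{\Sigma_t}W|D\phi|_N^2,\qquad \F[\phi](t)^2=\sum_{|I|\le N}\int_{\Sigma_t\cap\W}\theta w'\rho_I^2|\bar DZ^I\phi|^2,\\
\|\phi\|^2=\sup_{0\le t\le T}\E[\phi]^2+\int_0^T\big(\ka\E[\phi]^2+\F[\phi]^2\big)\,dt .
\end{gather*}
For $h^1$ we sum over the components of both types. For $\psi$ we use the norms $\widetilde\E$ and $\|\cdot\|_\sim$, defined in the same way from
\[
\tilde\theta=\tau^\delta\theta,\qquad \tilde w=(1+|q|)^{-1/2}\ \ (q<0),\qquad \tilde w=(1+q)^{1/2}\ \ (q\ge0),\qquad \widetilde W=\tilde\theta\tilde w .
\]
Both pairs $(\theta,w)$ and $(\tilde\theta,\tilde w)$ satisfy
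\begin{equation}\label{weights}
-\p_t\theta\ge\delta\ka\theta,\qquad 0\le w'\ls w/\q,\qquad w\ls\q^{5/4}w'\ \text{ in }\W .
\end{equation}
In $\W'$ they are related by
\begin{equation}\label{compare}
\tilde w\ls\q^{-1/2}w,\qquad w\ls\q\tilde w^2 .
\end{equation}

\subsection{Precise statement of the main theorem}

We consider smooth data $(\bar g,\bar k)$ on $\Sigma_0$, which is $\R^3$ if $\D=\M$ and $\{r\ge1\}$ if $\D=\M_e$. They satisfy the constraints
\[
\operatorname{Scal}(\bar g)-|\bar k|^2+(\tr\bar k)^2=2\Lambda,\qquad \operatorname{div}\bar k=d\tr\bar k .
\]
The sign of $\bar k$ is such that the data of $\g_H$ are $(e,He)$. We write
\begin{equation}\label{data}
\bar g=\Big(1+\frac{2M\chi(r)}r\Big)e+\bar h,\qquad \bar k=H\bar g+\hat k,
\end{equation}
assume that $\bar h\to0$ at infinity, and set
\begin{equation}\label{eps}
\e=|M|+\sum_{|\alpha|\le N}\big\|\langle x\rangle^{\frac12+\gamma+|\alpha|}\nabla^\alpha(\nabla\bar h,\hat k)\big\|_{L^2(\Sigma_0)} .
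\end{equation}

\begin{theorem}\label{main}
There are $\e_0,C>0$, depending only on $N,\gamma,\delta$, such that the following holds for all $H\in[0,1]$. If $\e\le\e_0$, the data have a smooth development $\g=\Theta^{-2}(m+h^0+h^1)$ on all of $\D$, in the gauge \eqref{gauge}. It satisfies $\|h^1\|+\|\psi\|_\sim\le C\e$ for every $T<1/H$, and
\begin{equation}\label{decay}
|h^1|_{N-2}\le\frac{C\e\,\tau^{2\delta}\q^{1/2}}{\s\,w^{1/2}},\qquad |\p h^1|_{N-2}\le\frac{C\e\,(\tau/\Theta)^\delta}{\s\,\q^{1/2}w^{1/2}} .
\end{equation}
If $\D=\M_e$, the boundary $r=\underline r(t)$ is spacelike. If $\D=\M$ and $H>0$, the development is future causally geodesically complete. In that case, in the region $r\le\tau/2$, the components of the Weyl tensor in an orthonormal frame adapted to $\Sigma_t$ satisfy
\begin{equation}\label{weyl}
|\mathbf W|\le C\e\,e^{-(1-\delta)Hs}\Big(\frac1{1+s}+H\Big)^{\frac52-\delta},
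\end{equation}
where $s=-H^{-1}\log\Theta$ is the proper time of the background.
\end{theorem}

Estimate \eqref{weyl} shows the change from polynomial to exponential decay at $s\sim\Lambda^{-1/2}$. We do not claim that its exponents are sharp.

\begin{remark}\label{cmc}
There are many such data. Let $(\bar g,\hat k)$ solve the constraints with $\Lambda=0$ and $\tr\hat k=0$, like the data in \cite{CK}. Then $(\bar g,\hat k+H\bar g)$ solves the constraints with $\Lambda=3H^2$, for every $H$ and with the same $\e$. This device is well known; compare \cite{LXZ}. Applied to the static slice of Schwarzschild, it gives a slice of Schwarzschild--de Sitter.
\end{remark}

\subsection{The vanishing $\Lambda$ limit}

Outgoing light rays are approximated by $r=r_H(t,u)=t-u-2M\int_0^t\Theta\tau^{-1}dt'$, with $u\in\R$ if $\D=\M$ and $u\le-2$ if $\D=\M_e$. Along them define
\[
\Psi_H(t,u,\omega)=\frac r\Theta\,\p_r\psi\Big|_{r=r_H(t,u)} .
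\]
Here $r/\Theta$ is the area radius of de Sitter space.

\begin{corollary}\label{limit}
Let $(\bar g_H,\bar k_H)$, for small $H\ge0$, be data with $\e\le\e_0$. Suppose that $M_H\to M_0$ and that $(\bar g_H,\bar k_H)\to(\bar g_0,\bar k_0)$ locally uniformly as $H\to0$.
\begin{enumerate}
\item The metrics $\g$ converge in $C^2_{\mathrm{loc}}$ to the $\Lambda=0$ development. Moreover
\[
\sup_{\D_H\cap\D_0}\s^{1-3\delta}\Big(\q^{-1/2}|h^1_H-h^1_0|+\Theta^\delta\q^{1/2}|\p(h^1_H-h^1_0)|\Big)\longrightarrow0 .
\]
\item The radiation field $\Psi_\infty=\lim_{t\to\infty}\Psi_0(t,\cdot)$ of the $\Lambda=0$ development exists. If $t_H\to\infty$ and $\sup_HHt_H<1$, then $\Psi_H(t_H,\cdot)\to\Psi_\infty$ locally uniformly in $(u,\omega)$.
\end{enumerate}
\end{corollary}

The choice $t_H=1/(2H)$ in (2) describes the wave as it crosses the cosmological horizon.

\begin{corollary}\label{bh}
Consider data on a manifold of any topology, with an end $\{r\ge R_0\}$ on which \eqref{data} holds and \eqref{eps} is finite and bounded uniformly in $H$. No smallness is assumed. There is $R$, independent of $H$, such that for $H\le1/R$ Theorem \ref{main} applies with $\D=\M_e$ to the data on $\{r\ge R\}$, in units of length $R$. If the data and masses converge as $H\to0$, then Corollary \ref{limit} applies as well.
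\end{corollary}

By Remark \ref{cmc}, this covers the families obtained from maximal perturbations of Kerr data of finite norm \eqref{eps}. It is a nonlinear counterpart of the external estimate of \cite{FST}, and it continues past the cosmological horizon to the conformal boundary.

\section{The bootstrap assumption and its consequences}\label{sec:boot}

We may assume $\e>0$. Let $\e_1=\e^{2/3}$. In Sections \ref{sec:boot} to \ref{sec:proof}, $h$ is a smooth solution of \eqref{gauge} and \eqref{red} on $\D\cap\{t\le T\}$, with the Cauchy data of Appendix \ref{app}, such that
\begin{equation}\label{BA}
\|h^1\|+\|\psi\|_\sim\le\e_1 .
\end{equation}
We abbreviate $\E=\E[h^1]$ and $\F=\F[h^1]$.

\subsection{Decay estimates}

\begin{lemma}\label{dec}
We have $[Dh^1]\ls\e_1\theta^{-1/2}\s^{-1}(\q w)^{-1/2}$ and $[h^1]\ls\e_1\tau^{2\delta}\s^{-1}\q^{1/2}w^{-1/2}$.
\end{lemma}

\begin{proof}
The first bound is \eqref{ks}. For the second, it suffices by \eqref{ks} to show that
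\[
\big\|w^{1/2}\q^{-1}|h^1|_N\big\|_{L^2(\Sigma_t)}\ls\e_1\tau^{2\delta}.
\]
Lemma \ref{hardy} bounds the left side by $\e_1(\tau/\Theta)^\delta$. This is enough for $t\le t_*=1/H-1$, where $\Theta\tau\ge1$. For $t\ge t_*$, integrate $\p_tZ^Ih^1$ in time from $t_*$. On this interval of unit length, $w$ and $\q$ change by bounded factors, while $\rho_I$ and $\Sigma_t$ decrease. The additional contribution is at most a constant times $\e_1\int_{t_*}^{1/H}(\tau/\Theta)^\delta dt\ls\e_1H^{-2\delta}\le\e_1\tau^{2\delta}$.
\end{proof}

The second bound does not degenerate as $\Theta\to0$. To include the mass term, set
\[
\bu=[h^1]+\e_1\s^{-1},\qquad \bd=[Dh^1]+\e_1\varrho\s^{-2}.
\]
Directly from its definition, $[h^0]\ls\e\s^{-1}$, $[Dh^0]\ls\e\varrho\s^{-2}$ and $[\p^2h^0]\ls\e\varrho\s^{-3}$. With \eqref{basic} and \eqref{sob} this gives
\begin{equation}\label{ud}
\begin{gathered}
{}[h]+[G]\ls\bu\ls\e_1\tau^{2\delta}\s^{-1}\q^{1/2}\ls\e_1\tau^{-1/4},\\
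[Dh]+[\p G]\ls\bd\ls\e_1\theta^{-1/2}\tau^{-1}\q^{-1/2}\ls\e_1\ka\tau^\delta\q^{-1/2},\\
[\p h^0]\ls\ka\bu,\qquad [\p^2h^0]\ls\ka\bd .
\end{gathered}
\end{equation}
In $\W$, let $\bff^2$ be the shell average of $\sum_{|I|\le N}\rho_I^2|\bar DZ^Ih^1|^2$. By Lemma \ref{vf} and \eqref{weights},
\begin{equation}\label{good}
[\pb h^1]\ls\bff+\ka[h^1],\qquad \int_{\Sigma_t\cap\W}\theta w'\bff^2\approx\F^2,\qquad \bff^2\ls\theta^{-1}\tau^{-2}\q^{1/4}\F^2 .
\end{equation}

\subsection{Consequences of the gauge condition}

In $\W$, the tensor $h^0$ solves the linearized gauge condition. Writing $\p_\alpha=\ell_\alpha\p_r+\pb_\alpha$ in \eqref{gauge}, we obtain
\begin{equation}\label{Y}
[Y(\p_rh^1)]\ls\bff+\ka[h^1]+\bu\bd\qquad\text{in }\W .
\end{equation}
Let $G_{LL}=G^{\alpha\beta}\ell_\alpha\ell_\beta$.

\begin{lemma}\label{LL}
There is a function $a(t)\ge0$ with $\int_0^T\ka^{-1}a^2\,dt\ls\e_1^2$ such that, in $\W$,
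\begin{equation}\label{GLL}
\q^{-1}[G_{LL}]\ls\e_1\ka+a,\qquad \Big|G_{LL}+\frac{4M\Theta}r\Big|\ls\e_1\ka\,\q\,\tau^{3\delta-\gamma}.
\end{equation}
If $\D=\M_e$, the boundary $r=\underline r(t)$ is spacelike for $t\le T$.
\end{lemma}

\begin{proof}
Let $v=h^1(L,L)$. Then $G_{LL}=-4M\Theta/r-v$, up to a term whose shell average is $O(\bu^2)=O(\e_1^2\tau^{4\delta-2}\q)$. Since $\p_rv=L^\nu Y_\nu(\p_rh^1)$, the quantity $[\p v]$ is bounded by the right side of \eqref{Y}.

Integrate $\p_rZ^Iv$ inwards from the outermost shell of $\W$, where $[h^1]\ls\e_1\tau^{2\delta-1-\gamma}$. On the shell with inner radius $r$, Cauchy--Schwarz on each shell gives
\[
[v]\ls\e_1\tau^{2\delta-1-\gamma}+\int_r^{4\tau}\big(\bff+\ka[h^1]+\bu\bd\big)\,dr' .
\]
We estimate the three integrals by \eqref{good}, Lemma \ref{dec} and \eqref{ud}. In each bound the first term comes from $q>0$ and the second from $q<0$:
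\begin{align*}
\int_r^{4\tau}\bff\,dr'&\ls\tau^{-1}\theta^{-1/2}\F\Big(\int_r^{4\tau}\frac{dr'}{w'}\Big)^{1/2}\ls\tau^{-1}\theta^{-1/2}\F\,\big(\tau^{\frac12-\gamma}+\q^{9/8}\big),\\
\int_r^{4\tau}\ka[h^1]\,dr'&\ls\e_1\ka\tau^{2\delta-1}\big(\tau^{1-\gamma}+\q^{3/2}\big),\\
\int_r^{4\tau}\bu\bd\,dr'&\ls\e_1^2\ka\tau^{3\delta-1}\big(\tau^{1/2}+\q\big).
\end{align*}
As $1\le\q\ls\tau$, we get $\q^{-1}[v]\ls a+\e_1\ka\tau^{3\delta-\gamma}$ with $a=\tau^{-\frac12-\gamma}\theta^{-1/2}\F$. Now $\ka^{-1}a^2=\Theta^{1-2\delta}\tau^{2\delta-2\gamma}\F^2\le\F^2$, which proves the first bound. For the second, repeat the argument without commutators. The term $\bff$ is then absent, because $|\pb h^1|\ls\ka|h^1|_1\ls\ka[h^1]$.

The boundary has conormal $\nu=\ell+\beta\,dt$ with $\beta=2M\Theta/\tau-b$, and
\[
g^{-1}(\nu,\nu)=-2b-\beta^2+\Big(G_{LL}+\frac{4M\Theta}\tau\Big)+O(|\beta||G|).
\]
On the boundary $\q\ls1+\log\tau$. By \eqref{GLL} and \eqref{ud}, the last two terms are $O(\e_1\min(\ka,1)\tau^{-\gamma/2})$. Hence $g^{-1}(\nu,\nu)\le-b$ for small $\e_0$.
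\end{proof}

\section{Energy estimate}\label{sec:energy}

\begin{proposition}\label{energy}
Assume \eqref{BA}. For a scalar $\phi$ of type $\sigma\in\{0,2\}$,
\[
\|\phi\|^2\ls\E[\phi](0)^2+\int_0^T\!\!\int_{\Sigma_t}\ka^{-1}W\,[P_\sigma\phi]^2 .
\]
The same estimate holds for $\|\phi\|_\sim$, with $\widetilde\E$ and $\widetilde W$.
\end{proposition}

The proof uses only the properties \eqref{weights} of the weights, so we write it for $(\theta,w)$.

\subsection{The basic estimate}

Fix a word $I$ with $|I|\le N$, and let $U=e^{-C_1Ht}\rho_I^2W$ for a large constant $C_1$. Note that $U\approx\rho_I^2W$. We claim that any $v$ of type $\sigma$ satisfies
\begin{equation}\label{basicE}
\sup_t\int_{\Sigma_t}U|Dv|^2+\iint\ka U|Dv|^2+\iint_\W\frac{w'}wU|\bar Dv|^2\ls\int_{\Sigma_0}U|Dv|^2+\iint\ka^{-1}U|P_\sigma v|^2 .
\end{equation}

\paragraph{Type $0$.} Consider the current $J^\alpha=g^{\alpha\beta}\p_\beta v\,\p_tv-\frac12\delta_0^\alpha g^{\beta\kappa}\p_\beta v\,\p_\kappa v$, for which $-J^0\approx|\p v|^2$. The flux through $r=\underline r(t)$ has a favourable sign, since that boundary is spacelike. So the divergence theorem gives
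\[
\int_{\Sigma_t}U(-J^0)+\iint\Big(J^\alpha\p_\alpha U+2\la U|\p_tv|^2+U\,P_0v\,\p_tv+U\,\mathrm{Err}\Big)\le\int_{\Sigma_0}U(-J^0),
\]
where $\mathrm{Err}=\p_\alpha G^{\alpha\beta}\p_\beta v\,\p_tv-\frac12\p_tG^{\beta\kappa}\p_\beta v\,\p_\kappa v$.

The factor $\Theta$ in $\rho_I$ decreases in time. The bound $|\nabla\log\varrho|\le H$ is compensated by the choice of $C_1$. Hence \eqref{weights} gives, for some $c>0$,
\begin{gather*}
U^{-1}J^\alpha\p_\alpha U\ge c\ka|\p v|^2+\frac{w'}w\ell_\alpha J^\alpha,\\
\ell_\alpha J^\alpha=\tfrac12|\pb v|^2+O\big(|G_{LL}||\p v|^2+|G||\pb v||\p v|\big).
\end{gather*}
Outside $\W$ we have $|\p G|+\q^{-1}|G|\ls\e_1\ka$, so all errors there are $O(\e_1\ka|\p v|^2)$. In $\W$, inserting $\p_\alpha=\ell_\alpha\p_r+\pb_\alpha$ gives
\[
|\mathrm{Err}|\ls\big(|\p_rG_{LL}|+|\pb G|\big)|\p v|^2+|\p G||\pb v||\p v| .
\]
We absorb the factors $|\pb v|$ into $\frac{w'}{4w}|\pb v|^2$. What remains is $|\p v|^2$ times
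\[
\q^{-1}[G_{LL}]+\ka\bu+\q^{5/4}\bd^2+\q^{-1}\bu^2\ls\e_1\ka+a ,
\]
by \eqref{ud} and \eqref{GLL}. The part $\e_1\ka$ is absorbed by $c\ka|\p v|^2$. For the part $a$, put $y(t)^2=\int_{\Sigma_t}U|\p v|^2$. Then
\[
\int ay^2\,dt\le\Big(\int\ka^{-1}a^2\Big)^{1/2}\Big(\int\ka y^2\Big)^{1/2}\sup y\ls\e_1\Big(\int\ka y^2+\sup y^2\Big),
\]
which is absorbed as well. Cauchy--Schwarz on the source term gives \eqref{basicE}. We simply discarded the damping term, so the estimate also holds with $g^{\alpha\beta}\p_\alpha\p_\beta$ in place of $P_0$.

\paragraph{Type $2$.} Put $f=v/\Theta$, so that $|Dv|\approx\Theta|\p f|+H|f|$ and $\bar Dv=\Theta\pb f$. Apply the undamped estimate to $f$, with the weight $\Theta^2U$, and use \eqref{conj}. The term $2\la G^{0\beta}\p_\beta f=O(\e_1\ka|\p f|)$ is absorbed. This controls $\Theta\p f$ and $\bar Dv$. To control $Hf$, use $\p_tU\le-\delta\ka U$ and $H=\la\Theta$:
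\[
\p_t(UH^2f^2)\le-\tfrac\delta2\ka UH^2f^2+C\ka U\Theta^2|\p_tf|^2 .
\]
Integrating this inequality completes the proof of \eqref{basicE}.

\subsection{Proof of Proposition \ref{energy}}

We apply \eqref{basicE} to $v=Z^I\phi$. By Lemma \ref{comm},
\[
\rho_I|P_\sigma Z^I\phi|\ls|P_\sigma\phi|_N+\ka|D\phi|_{|I|-1}+\rho_I|\mathcal C_I|,\qquad \mathcal C_I=G^{\alpha\beta}\p_\alpha\p_\beta Z^I\phi-\widetilde Z^I(G^{\alpha\beta}\p_\alpha\p_\beta\phi).
\]
In $\W$ we have the identity
\begin{equation}\label{split}
G^{\alpha\beta}\p_\alpha\p_\beta=G^{\alpha\beta}\pb_\alpha\p_\beta+G^{\alpha\beta}\ell_\alpha\omega^i\pb_\beta\p_i+G_{LL}\,\omega^i\p_r\p_i .
\end{equation}
Use it together with Lemma \ref{vf}(2), and outside $\W$ use the remark after that lemma. On each shell, $G^{\alpha\beta}\p_\alpha\p_\beta$ is then a sum of terms $B\,V\p$ with $V\in\V$ and
\[
[B]\ls\ka[G]+\one_\W\,\q^{-1}[G_{LL}]\ls\e_1\ka+a .
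\]
By Lemma \ref{vf}(3), $\rho_I|\mathcal C_I|$ is bounded by a sum of products $|B|_j|\p\phi|_k$ with $j,k\le N$ and $j+k\le N+1$. One of $j,k$ is at most $N-2$. By \eqref{sob}, the mean square of $\rho_I\mathcal C_I$ over the shell is $O([B]^2[\p\phi]^2)$. Therefore
\[
\iint\ka^{-1}W\rho_I^2\,\mathcal C_I^2\ls\int_0^T\big(\e_1^2\ka+\ka^{-1}a^2\big)\E[\phi]^2\,dt\ls\e_1^2\|\phi\|^2 .
\]
The term $\ka|D\phi|_{|I|-1}$ contributes $\iint\ka W|D\phi|_{|I|-1}^2$, which is controlled by \eqref{basicE} at lower order. Induction on $|I|$ gives the proposition with an extra term $C\e_1^2\|\phi\|^2$ on the right, and we absorb it.\qed

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{The source terms}

For a function $f$, set $\mathbf N(f)^2=\iint\ka^{-1}\tau^\delta Wf^2$. Because of the extra factor $\tau^\delta$, this norm controls source terms for $h^1$ and, by \eqref{compare}, for $\psi$ too.

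\begin{lemma}\label{source}
On each shell, $F=-\frac12\one_\W|\p_r\psi|^2\,\ell\otimes\ell+F'$, where $\mathbf N([F'])\ls\e+\e_1^2$. Also $\mathbf N(\ka\tau^\delta\bu\bd)\ls\e_1^2$.
\end{lemma}

\begin{proof}
We go through \eqref{F} using \eqref{ud}.
\begin{itemize}
\item Each term with $\la^2$ contains a factor $\la h_{0\nu}$, so it is $O(\ka\bu\bd)$.
\item The term with $\p^2h^0$, and the terms of $Q_0$ containing $\p h^0$, are $O(\ka\bu\bd)$.
\item The difference $Q-Q_0$ is $O(\bu\bd^2)=O(\ka\tau^\delta\bu\bd)$.
\item The last term of \eqref{F} is $O(\e\tau^{-3})$ and is supported in $r\le\tau/4$.
\end{itemize}
In $\W$, write $\p_\alpha h^1=\ell_\alpha\p_rh^1+\pb_\alpha h^1$ in the remaining part of $Q_0$. Apply Lemma \ref{null}, \eqref{good} and \eqref{Y}, and note that $\Pi\p_rh^1=\p_r\psi$. We obtain the stated decomposition with
\begin{equation}\label{Fprime}
[F']\ls\ka\tau^\delta\bu\bd+\one_\W\,\bff\,[Dh^1]+\one_{\W^c}[Dh^1]^2+\e\tau^{-3}\one_{r\le\tau/2}.
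\end{equation}

For the first term, $\bu\bd\ls\e_1\tau^{-1/4}[Dh^1]+\e_1\tau^{-1}\q^{-1}[h^1]+\e_1^2\varrho\s^{-3}$. Since $w\ls(\s/\varrho)^{1+2\gamma}$, \eqref{basic} gives
\begin{equation}\label{massint}
\int_{\Sigma_t}w\varrho^2\s^{-6}\ls\tau^{2\gamma-1}\int_{\Sigma_t}\s^{-4}\ls\tau^{2\gamma-2}.
\end{equation}
With Lemma \ref{hardy} and $\int\ka\theta\,dt\le1/\delta$, we find
\[
\mathbf N(\ka\tau^\delta\bu\bd)^2\ls\int_0^T\ka\tau^{3\delta}\big(\e_1^2\tau^{-1/2}\E^2+\e_1^4\theta\tau^{2\gamma-2}\big)\,dt\ls\e_1^4 .
\]
For the second term, \eqref{good} gives
\[
\mathbf N(\one_\W\bff[Dh^1])^2\ls\int_0^T\ka^{-1}\theta^{-1}\tau^{\delta-7/4}\F^2\E^2\,dt=\int_0^T\Theta^{1-2\delta}\tau^{3\delta-3/4}\F^2\E^2\,dt\ls\e_1^4 .
\]
Outside $\W$ we have $[Dh^1]\ls\e_1\ka\tau^{\delta-1/2}$, so the third term contributes $O(\e_1^2\int\ka\E^2)=O(\e_1^4)$ to $\mathbf N^2$. The last contributes $O(\e^2\int\tau^{\delta-2}dt)=O(\e^2)$.
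\end{proof}

\subsection{The estimate for $h^1$}

It remains to bound the term that violates the null condition. By \eqref{ks}, in $\W$ we have $[\p\psi]^2\ls\e_1^2\tau^{-2}\q^{-1}\widetilde W^{-1}$. Since $\theta/\tilde\theta^2=\Theta^{-2\delta}$, \eqref{compare} gives
\[
\ka^{-1}W[\p\psi]^4\ls\e_1^2\,\Theta^{2-2\delta}\frac w{\q\tilde w^2}\;\ka\widetilde W[\p\psi]^2\ls\e_1^2\,\ka\widetilde W[\p\psi]^2 .
\]
The spacetime integral of the right side is $O(\e_1^4)$. Appendix \ref{app} shows that $\E(0)\ls\e$. So Proposition \ref{energy} and Lemma \ref{source} give
\begin{equation}\label{imp1}
\|h^1\|\ls\e+\e_1^2 .
\end{equation}

\subsection{The estimate for $\psi$}

Let $k_{ij}=h^1_{ij}-h^1_{00}e_{ij}$ and $c=\zeta\Pi$, so that $\psi=ck$. Since $\Pi(\ell\otimes\ell)=0$, the bad term drops out:
\begin{equation}\label{psieq}
P_0\psi=cF'+2g^{\alpha\beta}\p_\alpha c\,\p_\beta k+\big(g^{\alpha\beta}\p_\alpha\p_\beta c-2\la\p_tc\big)k .
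\end{equation}
We have $|\p^jc|_N\ls\tau^{-j}$. In $\W$ the matrix $c$ depends only on $\omega$, so $m^{\alpha\beta}\p_\alpha c\,\p_\beta k$ contains only angular derivatives of $k$. In $\W'\setminus\W$ we have $\q\approx\tau$. Hence, on the shells that meet $\W'$,
\[
[P_0\psi]\ls[F']+\ka\bu\bd+\one_\W\tau^{-1}\bff+\ka\frac\q\tau\big([\p h^1]+\q^{-1}[h^1]\big).
\]
By \eqref{compare}, $\widetilde W\ls\tau^\delta\q^{-1/2}W$ there. So the first two terms are covered by Lemma \ref{source}. For the other two, \eqref{weights} gives
\[
\ka^{-1}\widetilde W\tau^{-2}\bff^2\ls\tau^{\delta-1}\q^{3/4}\theta w'\bff^2\ls\theta w'\bff^2,\qquad \ka^{-1}\widetilde W\Big(\ka\frac\q\tau\Big)^2\ls\ka W .
\]
By \eqref{good} and Lemma \ref{hardy}, they contribute $O(\|h^1\|^2)$. Lemma \ref{hardy} also gives $\widetilde\E[\psi](0)\ls\E(0)$. Proposition \ref{energy} and \eqref{imp1} now yield
\begin{equation}\label{imp2}
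\|\psi\|_\sim\ls\e+\e_1^2+\|h^1\|\ls\e+\e_1^2 .
\end{equation}

\subsection{Global existence}

Since $\e_1^2\le\e$, estimates \eqref{imp1} and \eqref{imp2} improve \eqref{BA} to $\|h^1\|+\|\psi\|_\sim\le C\e\le\e_1/2$ when $\e_0$ is small.

On compact subintervals of $[0,1/H)$, equation \eqref{red} is a quasilinear wave system with smooth coefficients, and the standard local theory applies. Smoothness and finiteness of the weighted norms propagate, the norms are continuous in $T$, and the solution continues as long as they remain small. If $\D=\M_e$, we first extend the data at time $T$ inwards. By Lemma \ref{LL} the boundary is spacelike, so for a short time the solution in $\M_e$ does not depend on the extension. The gauge condition propagates by Proposition \ref{reduced}.

Assumption \eqref{BA} holds with room to spare at $T=0$. By continuity, the solution exists on all of $\D$ and satisfies $\|h^1\|+\|\psi\|_\sim\le C\e$. Lemma \ref{dec}, with $C\e$ in place of $\e_1$, and \eqref{sob} give \eqref{decay}.

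\subsection{Completeness and curvature decay}

Let $\D=\M$ and $H>0$. In this paragraph only, constants may depend on $H$ and on the geodesic. The momentum $p=(p_0,\vec p\,)$ of a future causal geodesic of $\g$ satisfies $g^{\alpha\beta}p_\alpha p_\beta\in\{0,-\Theta^{-2}\}$ and
\[
\dot t=\Theta^2g^{0\beta}p_\beta,\qquad \dot p_i=-\tfrac12\Theta^2\p_ig^{\alpha\beta}p_\alpha p_\beta .
\]
Since $g$ is close to $m$, we have $g^{0\beta}p_\beta\approx|p|\ls|\vec p\,|+\Theta^{-1}$. By \eqref{decay}, $|\p g|\ls\Theta^{-\delta}$. Therefore $|d\vec p/dt|\ls\Theta^{-\delta}(|\vec p\,|+\Theta^{-1})$, and Gr\"onwall's inequality gives $|p|\ls\Theta^{-1}$. So an inextendible geodesic reaches $t=1/H$ and satisfies $\dot t\ls\Theta$. Its affine length is infinite.

Finally, in the region $r\le\tau/2$ we have, uniformly in $H$,
\[
|\p^2h|+|\p h|^2\ls\ka|\p h|_1+|\p h|^2\ls\e\ka\tau^{-3/2}(\tau/\Theta)^\delta .
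\]
By conformal invariance, the frame components of the Weyl tensor of $\g$ are $\Theta^2$ times those of $g$. Hence $|\mathbf W|\ls\e\Theta^{1-\delta}\tau^{\delta-5/2}$. This is \eqref{weyl}, because $\Theta=e^{-Hs}$ and $\tau\approx\min(1+s,1/H)$.\qed

\section{Proof of Corollaries \ref{limit} and \ref{bh}}\label{sec:lim}

\subsection{Convergence of the metric}

By \eqref{decay}, the $h_H$ are bounded in $C^3$ on compact sets, uniformly for small $H$. Every sequence $H\to0$ therefore has a subsequence along which $h_H$ converges in $C^2_{\mathrm{loc}}$. The limit solves \eqref{red} with $H=0$ and has the Cauchy data of $h_0$. By uniqueness it equals $h_0$, so the whole family converges.

By \eqref{decay}, the quantity in Corollary \ref{limit}(1) is $O(\e\s^{-\delta})$ uniformly in $H$. It is thus small outside a large compact set, and it tends to zero on that set. This proves (1).

\subsection{Convergence of the radiation}

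Fix $c>0$ and a bounded range of $u$; constants may now depend on both. Consider the points of the ray $r=r_H(t,u)$ where $\Theta\ge c$ and $t\ge t_0$, with $t_0$ large and independent of $H$. These points lie in $\W$ and satisfy $\ka\approx\tau^{-1}$ and $\q\ls\tau^\delta$. So
\[
|h|_2\ls\tau^{3\delta-1},\qquad |\p h|_2\ls\tau^{\delta-1}.
\]
Without commutators, the term $\bff$ in \eqref{Fprime} may be replaced by $\ka[h^1]$. Then \eqref{psieq} gives $P_0\psi=O(\tau^{4\delta-3})$.

On the other hand, $-\p_t^2+\p_r^2=2L\p_r-L^2$ and $\p_t=L-\p_r$. Each $\pb$ gains a factor $\tau^{-1}$. Using \eqref{split}, we find
\[
P_0\psi=2L\p_r\psi+2\Big(\frac1r+\la\Big)\p_r\psi+G_{LL}\,\p_r^2\psi+O(\tau^{4\delta-3}).
\]
By \eqref{GLL}, $G_{LL}=-4M\Theta/\tau+O(\tau^{4\delta-1-\gamma})$. The derivative along the ray is $L-2M\Theta\tau^{-1}\p_r$, and applied to $\log(r/\Theta)$ it gives $r^{-1}+\la+O(\tau^{-2})$. Therefore
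\[
|\p_t\Psi_H|\ls\tau^{5\delta-1-\gamma}\le\tau^{-1-\gamma/2},
\]
uniformly in $H$. In particular $\Psi_\infty$ exists. For $t_0\le t_1\le t_H$ we get
\[
|\Psi_H(t_H)-\Psi_\infty|\le|\Psi_H(t_1)-\Psi_0(t_1)|+Ct_1^{-\gamma/2}.
\]
Let $H\to0$ using (1), and then let $t_1\to\infty$. This proves Corollary \ref{limit}.\qed

\subsection{Proof of Corollary \ref{bh}}

Set $x=Rx'$ and divide the metric by $R^2$. This replaces $H$ by $RH\le1$ and $M$ by $M/R$. The sum in \eqref{eps}, taken over $|x'|\ge1$, is at most $CR^{-1-\gamma}$ times its original value. So $\e\le\e_0$ for large $R$, independently of $H$.\qed

\appendix
\section{The Cauchy data for the reduced equations}\label{app}

Let $n=(1-2M\chi(r)/r)^{1/2}$. At $t=0$ we prescribe
\[
g_{00}=-n^2,\qquad g_{0i}=0,\qquad g_{ij}=\bar g_{ij},\qquad \p_tg_{ij}=2n\bar k_{ij}-2H\bar g_{ij},
\]
and we determine $\p_tg_{0\nu}$ from \eqref{gauge}. Then $\g$ induces $(\bar g,\bar k)$ on $\Sigma_0$, and $h^1_{0\nu}=0$, $h^1_{ij}=\bar h_{ij}$. We show that $\E(0)\ls\e$.

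Let $\mu=\langle x\rangle/\varrho$, so that $\mu\le\langle x\rangle$ and $\mu H\ls1$. Define
\[
X_j=\sum_{|\alpha|\le N-j}\big\|w^{1/2}\mu^j\langle x\rangle^{|\alpha|}\p_t^j\nabla^\alpha Dh^1\big\|_{L^2(\Sigma_0)} .
\]
From the explicit form of the fields $Z$, we have $\E(0)\ls\sum_{j\le N}X_j$.

We first bound $X_0$. We have $\p_th^1_{ij}=2n\hat k_{ij}+2H(n-1)\bar g_{ij}-\p_th^0_{ij}$. For $r\ge1/4$ the terms linear in $M$ cancel. They also cancel in the formula for $\p_th^1_{0\nu}$, because $h^0$ solves the linearized gauge condition there. Consequently $\p_th^1$ is a sum of the following terms, with corresponding bounds for their weighted spatial derivatives:
\begin{itemize}
\item terms linear in $(\nabla\bar h,\hat k)$, with bounded coefficients;
\item a compactly supported term of size $|M|$;
\item terms of size $|M|\varrho\langle x\rangle^{-2}\big(|\bar h|+|M|\langle x\rangle^{-1}\big)$.
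\end{itemize}
Now $w\ls\langle x\rangle^{1+2\gamma}$. Hardy's inequality, the Sobolev inequality on dyadic shells and \eqref{massint} therefore give $X_0\ls\e$.

Next we express $\mu\p_tDh^1$ without second time derivatives. Its components $\mu\p_t\nabla h^1$ and $\mu\p_t(\la h^1_{0\nu})$ are bounded by $\langle x\rangle|\nabla Dh^1|+|Dh^1|$. Solving $Ph^1=F$ for $\p_t^2h^1$ bounds $\mu\p_t^2h^1$ by the same quantity plus $\mu|F|$. Apart from a compactly supported term of size $|M|$, the function $\mu F$ consists of products of the forms
\[
(\mu\,\p h)\,\p h,\qquad h\,Dh,\qquad h\,\mu\,\p^2h^0 ,
\]
which are estimated by the same three tools. Differentiating these identities gives $X_{j+1}\ls\e+\sum_{i\le j}X_i$ for small $\e$. By induction, $\E(0)\ls\e$.

\end{document}
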